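# Cooperation in network creation beyond trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedrich, Gawendowicz, Lenzner and Zahn proved that, in the bilateral network creation game, trees stable against coalitions of size three have constant price of anarchy. For general graphs and unrestricted coalitions they proved a bound of $O(\log n/\log\log\log n)$.

We improve the general bound to $O(\sqrt{\log n})$, and to $O(1)$ for every edge price $\alpha\ge n2^{-c\sqrt{\log n}}$, including $\alpha=n$. We also answer their main open question negatively. On general graphs, coalitions of any fixed size allow a price of anarchy of $\Omega(\sqrt{\log n})$, and coalitions of size $n^{o(1)}$ do not give a constant bound. The same construction shows that the price of anarchy of the original unilateral game of Fabrikant et al. is not constant.

## 1. Introduction

### The model

In the bilateral network creation game of Corbo and Parkes [CP], the agents are the $n$ vertices of a graph $G=(V,E)$. Agent $u$ pays
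$$\alpha\deg(u)+D(u),\qquad D(u)=\sum_{x\in V}\operatorname{dist}(u,x).$$
Disconnection has prohibitive cost.

A coalition $\Gamma\subseteq V$ may delete edges with an endpoint in $\Gamma$ and add edges with both endpoints in $\Gamma$. Following [FGLZ], $G$ is a *bilateral $t$-strong equilibrium* ($t$-BSE) if no coalition of size at most $t$ has a move that strictly benefits all its members. A *BSE* is an $n$-BSE.

We assume $\alpha\ge1$, since for $\alpha<1$ the only equilibrium is the clique, which is optimal. The star then minimises the total cost, at $2(n-1)(\alpha+n-1)$. Let $\rho(G)$ be the total cost of $G$ divided by this optimum. The *price of anarchy* (PoA) is the largest $\rho(G)$ over all equilibria.

Logarithms are binary, $z^+=\max(z,0)$, and $B_j(u)$ is the ball of radius $j$ around $u$.

### Previous results

Friedrich et al. [FGLZ] proved the following.

* Every **tree** in 3-BSE has $\rho\le25$. They call it the most pressing open question whether their tree bounds carry over to general networks, and they single out 3-BSE.
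* Every BSE has $\rho\le3+2/\varepsilon$ if $\alpha\le n^{1-\varepsilon}$, and $\rho\le5$ if $\alpha\ge n\log n$. For all $\alpha$ it has $\rho=O(\log n/\log\log\log n)$. They conjecture a constant bound and show that their method cannot give one at $\alpha=n$.

These are the bounds reported in the follow-up [GLW], and I know of no later improvement. Optimising the parameter in their proof gives $O(\log n/\log\log n)$.

In the unilateral game [FLMPS], each edge is bought by one endpoint, and the PoA of Nash equilibria has long been conjectured to be constant. This is known for $\alpha\le n^{1-\varepsilon}$ [DHMZ] and for $\alpha>(1+\varepsilon)n$ [AM]. The general upper bound is $2^{O(\sqrt{\log n})}$ [DHMZ]. Schlegel [S] recently proved a nonconstant lower bound for the max-distance variant and notes that the construction does not work for sums of distances. To my knowledge no nonconstant lower bound was known for the sum game.

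### New results

**Theorem 1.** There is an absolute constant $c>0$ such that every BSE $G$ satisfies
$$\rho(G)=\begin{cases}O(1)&\text{if }\alpha\ge n2^{-c\sqrt{\log n}},\\[2pt] O\big(\log n/\log(n/\alpha)\big)&\text{otherwise.}\end{cases}$$
In particular, $\rho(G)=O(\sqrt{\log n})$ for every $\alpha$.

The first case is the new part. The second follows from the method of [FGLZ].

**Theorem 2.** Let $t,k\ge2$ and let $q\ge1000t$ be a prime power. There is an explicit graph with $n\le(q+1)^{2k^2}$ vertices that is a $t$-BSE for some $\alpha\in[1,n]$ and has $\rho\ge(k-1)/2$. Consequently:

* for every fixed $t\ge2$, the PoA of $t$-BSE is $\Omega(\sqrt{\log n/\log t})$ for infinitely many $n$;
* the PoA of $t(n)$-BSE is unbounded whenever $t(n)=n^{o(1)}$.

**Theorem 3.** For infinitely many $n$ and suitable $\alpha$, the unilateral sum game has a strict Nash equilibrium whose cost is $\Omega(\sqrt{\log n/\log\log n})$ times the optimum.

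The conjecture for unrestricted coalitions remains open for those $\alpha=n^{1-o(1)}$ that lie below $n2^{-c\sqrt{\log n}}$. Section 5 shows that proving it would yield a bound for the degree–diameter problem.

## 2. Proof of Theorem 1

The idea is as follows. Apart from shallow pendant trees, a BFS tree of an equilibrium grows by a factor $O(1+n/\alpha)$ per level. A coalition can afford an overlay network that grows faster, so typical distances are short. Short distances and slow growth force a vertex of very large degree, and the grand coalition can turn that vertex into a hub.

### 2.1 Preliminaries

Let $G$ be a BSE; it is connected. Let $r$ minimise $D$, and put
$$h(x)=\operatorname{dist}(r,x),\qquad \ell=\frac{D(r)}n,\qquad\lambda=\frac n\alpha,\qquad\beta=1+\frac\alpha n,\qquad g=\lceil44(1+\lambda)\rceil.$$

By [FGLZ, §3.1], a connected graph in which no agent gains by deleting an edge satisfies $\rho\le(\alpha+D(r))/(\alpha+n-1)$. Hence
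$$\rho(G)\le1+2\ell/\beta.\tag{1}$$
We may therefore assume $\ell\ge\beta$.

**Lemma 4.**

(a) For every $u$, $\sum_x(h(x)-\operatorname{dist}(u,x))^+\le\beta n$.

(b) If a graph $G'$ on $V$ has diameter at most $J$ and $\deg_{G'}(u)\le\deg_G(u)+a$ for all $u$, then $\ell\le J+a\alpha/n$.

(c) If $|B_j(r)|\ge n/2$, then $\ell\le2j+2+\beta$.

*Proof.* (a) Suppose the sum exceeds $\beta n=n+\alpha$. Then $u\notin B_1(r)$. Since $D(u)\ge D(r)$, the sum $\sum_x(\operatorname{dist}(u,x)-h(x))^+$ also exceeds $n+\alpha$. Adding the edge $ru$ thus saves both endpoints more than $\alpha$, a contradiction.

(b) Otherwise every agent gains when the coalition $V$ moves to $G'$.

(c) Join the vertices outside the ball to distinct vertices inside it, and apply (b). ∎

We use the generalised de Bruijn graphs [II]. For an integer $b\ge2$, join each $i\in\mathbb Z_M$ to $bi,bi+1,\dots,bi+b-1$, ignoring loops. Each vertex reaches $b^j$ consecutive residues within $j$ steps. So this graph on $M$ vertices has
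$$\text{maximum degree}\le2b,\qquad\text{diameter}\le\lceil\log M/\log b\rceil.\tag{2}$$

Fix a BFS tree $T$ rooted at $r$. Write $T_v$ for the vertex set of the subtree of $v$, and $v^-$ for the parent of $v$. Every vertex counts as its own ancestor.

Call $v\ne r$ *pendant* if no non-tree edge has an endpoint in $T_v$. All other vertices are *core* vertices. Ancestors of core vertices are core.

### 2.2 Pendant trees are shallow

This step adapts the tree argument of [FGLZ]. Put $s=\lfloor4\alpha/n\rfloor+2$ and $R=5s+1\le21\beta$.

**Lemma 5.** At least $7n/8$ vertices have a core ancestor within distance $R$.

*Proof.* Let $v$ be pendant with a core parent. Then $T_v$ induces a tree, attached to the rest of $G$ by a bridge. Since $D(r)\le D(v)\le D(r)+h(v)(n-2|T_v|)$, we have $|T_v|\le n/2$.

Let $y\in T_v$ have a descendant $z$ exactly $s$ levels below it. Consider replacing the edge $y^-y$ by $y^-z$. Agent $z$ keeps her distances inside $T_y$ and gets $s$ closer to all other vertices, saving at least $sn/2>2\alpha$. Agent $y^-$ keeps her degree, saves $s|T_z|$, and loses at most $s|T_y\setminus T_z|$. Stability therefore gives
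$$|T_z|\le|T_y|/2.\tag{3}$$

Next suppose that two vertices of $T_v$ of equal depth both have descendants $2s+1$ levels below them. Going down $s+1$ levels gives vertices $y,y'$ of equal depth with $\operatorname{dist}(y,y')\ge2s+4$. They have descendants $z,z'$, respectively, a further $s$ levels down. Assume $|T_y|\le|T_{y'}|$.

Let the coalition $\{y^-,z,z'\}$ make the replacement above and also add $zz'$.

* Agent $z$ pays $2\alpha$ more and saves more than $2\alpha$.
* Agent $z'$ pays $\alpha$ more. She is now within $s+1$ of $y$, so none of her distances increases. She gets $s-1$ closer to every vertex outside $T_v$, saving at least $(s-1)n/2>\alpha$.
* Agent $y^-$ keeps her degree and loses at most $s|T_y|$. Her distance to $y'$ falls from at least $2s+3$ to at most $s+2$, which saves at least $(s+1)|T_{y'}|$.

All three gain, a contradiction.

Hence all vertices at least $5s+1$ levels below $v$ descend from a single vertex $3s$ levels below $v$. Applying (3) three times shows that there are at most $|T_v|/8$ of them. All other vertices of $T_v$ are within $R$ of $v^-$. Summing over $v$ proves the lemma. ∎

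### 2.3 The core grows slowly

**Lemma 6.** For every integer $j\ge1$, at most $\ell^2g^{j+2}$ core vertices have depth at most $j$.

*Proof.* For $v\ne r$, let $\delta_v(x)$ be the increase of $\operatorname{dist}(v^-,x)$ when $v^-v$ is deleted. If $\delta_v(x)>0$, then every shortest path from $v^-$ to $x$ starts with $v^-v$. Stability gives
$$\sum_x\delta_v(x)\ge\alpha.\tag{4}$$

Routing through $r$ gives
$$\delta_v(x)\le h(v^-)+h(x)-\operatorname{dist}(v^-,x)\le2\min\{h(v^-),h(x)\}\qquad(x\notin T_v).\tag{5}$$

Suppose a non-tree edge $ab$ has $a\in T_v$ and $b\notin T_v$. The walk from $v^-$ through $r$, $b$ and $a$ to $v$ avoids $v^-v$ and has length $h(a)+h(b)\le2h(a)+1$. So in this case
$$\delta_v(x)\le2h(a)\qquad\text{for all }x.\tag{6}$$

Put $K=4+8\lambda\ell$ and $W(v)=\sum_{x\in T_v}h(x)$. Call $v$ *light* if $W(v)\le\alpha/(4K)$, and *heavy* otherwise. Descendants of light vertices are light. Since $W(r)=n\ell\ge\alpha$, the root is heavy. Each level contains at most $4K\lambda\ell\le K^2$ heavy vertices.

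**Claim A.** *If $v$ is light and $v^-v$ is not a bridge, then $\sum_{x\in T_v}\delta_v(x)\le\alpha/2$.*

Among the vertices of $T_v$ incident with a non-tree edge leaving $T_v$, choose $a$ of minimum depth $\mu$. If $\mu\le Kh(v)$, then (6) bounds the sum by $2KW(v)\le\alpha/2$.

Suppose instead that $\mu>Kh(v)$. Let $z$ be the ancestor of $a$ at depth $\lceil\mu/K\rceil$, and let $y=z^-$. Then $y\in T_v$ and $h(y)<\mu/K$. We show that $z$ violates (4).

For $x\in T_z$, (6) gives $\delta_z(x)\le2\mu\le2Kh(x)$. For $x\in T_v\setminus T_z$, (5) gives $\delta_z(x)\le2h(x)$. So $T_v$ contributes at most $2KW(v)\le\alpha/2$.

Now let $x\notin T_v$ with $\delta_z(x)>0$. A shortest $y$–$x$ path avoids $v^-$, since otherwise we could replace its initial part by the tree path from $y$ to $v^-$. It therefore leaves $T_v$ by a non-tree edge, from depth at least $\mu$. Thus
$$h(x)\ge\operatorname{dist}(y,x)-h(y)\ge\mu-2h(y)\ge\mu/2.$$
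By (5), $\delta_z(x)\le2h(y)\le4h(x)/K$. These vertices contribute at most $4n\ell/K<\alpha/2$. The total is less than $\alpha$, contradicting (4).

**Claim B.** *Every light core vertex $v$ satisfies $\sum_{x\notin T_v}\delta_v(x)\ge\alpha/2$.*

By (4) and Claim A, it suffices to show that $v^-v$ is not a bridge. Suppose it is. As $v$ is core, some non-tree edge then has both ends in $T_v$. So some tree edge $z^-z$ inside $T_v$ is not a bridge.

The function $\delta_z$ vanishes outside $T_v$. It sums to at most $\alpha/2$ on $T_z$ by Claim A, and to at most $2W(v)<\alpha/2$ on $T_v\setminus T_z$ by (5). This contradicts (4).

**Claim C.** *Let $\Pi$ be a downward path in $T$ ending at depth at most $j$. Let $U$ be the set of light core vertices outside $\Pi$ whose parent is on $\Pi$. Then $|U|\le4\lambda j$.*

Fix $x$. List the vertices $v\in U$ with $x\notin T_v$ and $\delta_v(x)>0$ as $v_1,v_2,\dots$, in order of depth. Their parents $u_1,u_2,\dots$ are distinct, because every shortest $u_i$–$x$ path starts with $u_iv_i$. By (5), $\delta_{v_1}(x)\le2h(u_1)$.

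For $i>1$, a shortest $u_{i-1}$–$x$ path avoids $u_i$, since otherwise it could start along $\Pi$. So $u_i$ can avoid the edge $u_iv_i$ by walking up to $u_{i-1}$ and following that path. By the triangle inequality,
$$\delta_{v_i}(x)\le2\big(h(u_i)-h(u_{i-1})\big).$$
These bounds telescope to $\sum_i\delta_{v_i}(x)\le2j$. Summing over $x$ and using Claim B gives $|U|\alpha/2\le2jn$, as claimed.

**Counting.** Number the light core children of each vertex $0,1,2,\dots$. A core vertex of depth at most $j$ is determined by three pieces of data:

* its deepest heavy ancestor, with at most $(j+1)K^2$ choices;
* its distance from that ancestor, with at most $j+1$ choices;
* the sequence of child numbers along the path from that ancestor.

By Claim C, the child numbers sum to at most $4\lambda j$. So there are at most $\binom{j+\lfloor4\lambda j\rfloor}{j}\le(e(1+4\lambda))^j$ sequences of each length. Since $(j+1)^2\le4^j$, $4e(1+4\lambda)\le g$ and $K\le g\ell$, the total is at most $\ell^2g^{j+2}$. ∎

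### 2.4 An overlay coalition

**Lemma 7.** $\ell=O(\beta\log g)$.

*Proof.* Assume $\ell>100\beta$ and put $j=\lfloor\ell/4\rfloor$, so that $\ell^2\le2^j$. Let $S$ be the set of core vertices of depth $j$. By Lemma 6, $|S|\le(2g)^{j+2}$.

We have $2(j+R)+2+\beta\le\ell/2+45\beta<\ell$. By Lemma 4(c), more than $n/2$ vertices have depth greater than $j+R$. By Lemma 5, the set $X$ of vertices with an ancestor in $S$ therefore has size at least $n/4$.

Let the coalition $S$ add the graph (2) on $S$, with $b=4g$, and delete nothing. The added graph has diameter at most
$$(j+2)\Big(1-\frac1{\log(4g)}\Big)+1\le j-\sigma,\qquad\text{where }\sigma=\frac j{\log(4g)}-3.$$
If $\sigma\le0$ we are done, so assume $\sigma>0$.

After the move, every $u\in S$ is within $h(x)-\sigma$ of every $x\in X$. By Lemma 4(a), she saves at least
$$\sum_{x\in X}\big(\operatorname{dist}(u,x)-h(x)+\sigma\big)\ge\sigma n/4-\beta n.$$
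She pays at most $8g\alpha\le360\beta n$ more. Stability forces $\sigma\le1444\beta$, which proves the lemma. ∎

### 2.5 Completing the proof

**Case $\alpha\ge n$.** Here $g\le88$, so (1) and Lemma 7 give $\rho=O(1)$.

**Case $n2^{-c\sqrt{\log n}}\le\alpha<n$.** Here $\beta\le2$, $R\le31$ and $\ell=O(\log g)$. Let $A$ be the set of core vertices of depth at most $4\ell$, and let $M=|A|$. Lemma 6 gives $M\le2^{O(\log^2g)}$.

Since $\log g\le c\sqrt{\log n}+7$, a sufficiently small absolute constant $c$ ensures $(2M)^{32}<n$ for all large $n$. Bounded $n$ is trivial, as $\ell\le n$.

By Markov's inequality, at least $3n/4$ vertices have depth at most $4\ell$. By Lemma 5, at least $n/2$ vertices are therefore within distance $31$ of $A$. Some vertex $w$ has degree at least $2M$, since otherwise $n/2\le M(2M)^{31}$.

Choose distinct neighbours $a_1,b_1,\dots,a_M,b_M$ of $w$. Delete the edges $wb_i$. Then add, where absent, the edges $a_ib_i$ and all edges from $w$ to $A\setminus\{w\}$. The degree of $w$ does not rise, and every other degree rises by at most $2$.

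Every former neighbour of $w$ is still within distance $2$ of $w$. So every vertex that was within $31$ of $A$ is now within $32$ of $w$, whether or not its shortest path from $A$ passed through $w$.

Join the remaining vertices, at most $n/2$ of them, to distinct vertices of this ball. The resulting graph has diameter at most $66$, and degrees have risen by at most $3$. Lemma 4(b) gives $\ell\le69$, so $\rho=O(1)$.

**Case $\alpha<n2^{-c\sqrt{\log n}}$.** Apply Lemma 4(b) to the graph (2) on $V$ with $b=\lceil\lambda\rceil$. This gives $\ell\le\log n/\log\lambda+5$. Since $c\sqrt{\log n}<\log\lambda\le\log n$, Theorem 1 follows from (1). ∎

## 3. A family of flag graphs

Cames van Batenburg and Korsky [CK] used odd and even flags to attain the Moore bound asymptotically. We use their compatibility graph and their routing lemma. Instead of their halved graph we take a polarity quotient, as in the classical Erdős–Rényi–Brown construction. The additional property we need is that each edge serves a large set of destinations that a few other edges cannot serve.

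### Construction

Let $k\ge2$ and let $q\ge80$ be a prime power. Put
$$m=2k+1,\qquad L=2k,\qquad N=\binom m2=k(2k+1),\qquad d=(q+1)^k,\qquad\gamma=80/q.$$

An *odd flag* is a chain $x_1\subset x_3\subset\dots\subset x_{2k-1}$ of subspaces of $\mathbb F_q^m$, where subscripts give dimensions. An *even flag* is a chain $y_2\subset y_4\subset\dots\subset y_{2k}$. By convention, the member of dimension $m$ is the whole space.

An odd and an even flag are *compatible* if together they form a complete flag. Let $I$ be the bipartite compatibility graph. It is $d$-regular, because each of the $k$ missing subspaces can be chosen independently in $q+1$ ways.

Taking orthogonal complements for the standard bilinear form is an involution $x\mapsto x^\perp$. It exchanges odd and even flags and preserves compatibility.

Define $G^\circ$ on the odd flags by joining $u$ and $v$ when $u$ is compatible with $v^\perp$. This relation is symmetric, and each vertex has $d$ neighbours, possibly including itself. Let $G=G_{k,q}$ be $G^\circ$ without its loops.

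Applying $\perp$ to every second vertex turns walks in $G^\circ$ into walks in $I$, and conversely. Let $\mathcal N_j(w)$ be the set of endpoints of walks of length exactly $j$ from $w$ in $G^\circ$. For $j\ge1$ we have $B_j(w)=\mathcal N_j(w)\cup\mathcal N_{j-1}(w)$, and regularity gives $|\mathcal N_{j-1}(w)|\le|\mathcal N_j(w)|$.

We use the following standard facts from the Bruhat decomposition [AB]. For complete flags $F,F'$ there are a basis $(e_i)$ and a unique permutation $\pi$, the *position* of $F'$ relative to $F$, such that
$$F_i=\langle e_1,\dots,e_i\rangle,\qquad F'_i=\langle e_{\pi(1)},\dots,e_{\pi(i)}\rangle.$$
For fixed $F$, exactly $q^{\operatorname{inv}\pi}$ flags have position $\pi$, where $\operatorname{inv}$ counts inversions. Changing one subspace of $F'$ changes $\operatorname{inv}\pi$ by at most one.

**Proposition 8.** There are sets $P(u,v)\subseteq V(G)$, one for each ordered pair of adjacent vertices, all of the same size $p$, with the following properties.

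1. $G$ has diameter at most $L$, and $n\le d^L$.
2. $q^N/d^2\le p\le n/d$, and for fixed $u$ the sets $P(u,v)$ are pairwise disjoint.
3. If $x\in P(u,v)$, then every $u$–$x$ path of length $L$ starts with $uv$.
4. For every $w$, $\sum_x(L-1-\operatorname{dist}(w,x))^+\le\gamma p$. In particular, $|B_{L-2}(w)|\le\gamma p$.
5. If $w\ne v$, then $|P(u,v)\cap B_{L-1}(w)|\le\gamma p$.

*Proof.* **Property 1.** This is the routing argument of [CK]. Extend two odd flags to complete flags, given by two orderings of one basis. Odd–even transposition sort transforms one ordering into the other in $m$ rounds. The rounds alternately change only even-dimensional and only odd-dimensional subspaces, and we may start and end with the former kind. This gives a walk of length $2k$ in $I$ between the two odd flags. So $\mathcal N_L(u)=V(G)$ for every $u$.

**Definition of the sets, and property 2.** For $u,v$ adjacent in $G^\circ$, let $F$ be the complete flag formed by $u$ and $v^\perp$. For even $b\in[2,2k]$, call a subspace $X$ of dimension $m-b$ *admissible* if $X\cap F_{b+1}$ is one-dimensional and lies in $F_b$ but not in $F_{b-1}$. Let $P(u,v)$ be the set of odd flags $x$ such that $x_{m-b}$ is admissible for every such $b$.

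The group $GL_m(q)$ is transitive on complete flags, so these sets have a common size $p$. If $x\in P(u,v)$, then
$$(v^\perp)_b=u_{b-1}+(x_{m-b}\cap u_{b+1})\qquad\text{for all even }b.\tag{7}$$
So $u$ and $x$ determine $v$. This gives disjointness and $p\le n/d$.

Exactly $q^N$ complete flags $F'$ have the order-reversing position relative to $F$. For each of them, $F'_{m-b}\cap u_{b+1}$ is one-dimensional and not contained in $u_{b-1}$. The odd part of $F'$ therefore lies in $P(u,v')$, where $v'$ is defined by (7). There are $d$ choices of $v'$, and each odd flag has $d$ completions. Hence $q^N\le d^2p$.

**Property 3.** We first show that
$$x\in\mathcal N_{L-1}(w)\quad\Longrightarrow\quad x_{m-b}\cap(w^\perp)_b\ne0\ \text{ for all even }b.\tag{8}$$
Take a walk $w^\perp=z^0,z^1,\dots,z^{L-1}=x$ in $I$. Then
$$z^0_b\supset z^1_{b-1}\supset\dots\supset z^{b-1}_1\subset z^b_2\subset\dots\subset z^{L-1}_{m-b},$$
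so both subspaces in (8) contain $z^{b-1}_1$.

Now let $x\in P(u,v)$, and let $w$ be the second vertex of a $u$–$x$ path of length $L$. Each $(w^\perp)_b$ lies between $u_{b-1}$ and $u_{b+1}$. By (8), it contains the one-dimensional space $x_{m-b}\cap u_{b+1}$. By (7), $w=v$.

**Property 4.** Fix a completion $F$ of $w$. Let $F'$ be any completion of any $x\in\mathcal N_{L-2}(w)$. Complete flags are the edges of $I$, and two edges with a common endpoint differ in at most $k$ subspaces. We can pass from $F$ to $F'$ in $L-1$ such steps. So the position of $F'$ has at most $k(L-1)=N-2k$ inversions.

Also
$$\sum_\pi2^{-(N-\operatorname{inv}\pi)}=\sum_\pi2^{-\operatorname{inv}\pi}=\prod_{i=2}^m\big(1+\tfrac12+\dots+2^{-(i-1)}\big)\le2^{2k}.$$
Therefore
$$d\,|\mathcal N_{L-2}(w)|\le\sum_{\operatorname{inv}\pi\le N-2k}q^{\operatorname{inv}\pi}\le q^N\Big(\frac2q\Big)^{2k}\sum_\pi2^{-(N-\operatorname{inv}\pi)}\le q^N\Big(\frac{16}{q^2}\Big)^k.$$
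Using $q^N\le d^2p$, we get $|\mathcal N_{L-2}(w)|\le(16(q+1)/q^2)^kp\le(17/q)^kp$. The sum in property 4 is thus at most
$$L\,|B_{L-2}(w)|\le4k(17/q)^kp\le68p/q.\tag{9}$$

**Property 5.** Let $F$ again be formed by $u$ and $v^\perp$. Choose an even $b$ with $Y:=(w^\perp)_b\ne F_b$.

Every admissible $(m-b)$-space equals $\langle e_b,e_{b+2},e_{b+3},\dots,e_m\rangle$ for some basis adapted to $F$. So the stabiliser of $F$ is transitive on these spaces, and it preserves $P(u,v)$. For uniform $x\in P(u,v)$, the space $x_{m-b}$ is therefore uniform among the admissible $(m-b)$-spaces.

We sample such a space as follows. Choose $\xi_1\in F_b$ and $\xi_2,\dots,\xi_{m-b}\in\mathbb F_q^m$ uniformly and independently. Condition on the event that $\xi_1\notin F_{b-1}$ and that $\xi_2,\dots,\xi_{m-b}$ are linearly independent modulo $F_{b+1}$. On this event the span is admissible, and by symmetry it is uniform. The event fails with probability at most
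$$\frac1q+\sum_{i\ge1}q^{-i}\le\frac2{q-1}.$$

If the span meets $Y$ nontrivially, then the $\xi_i$ are dependent modulo $Y$. Before conditioning, $\Pr(\xi_1\in Y)\le1/q$ because $Y\ne F_b$. For $i\ge2$,
$$\Pr\big(\xi_i\in Y+\langle\xi_1,\dots,\xi_{i-1}\rangle\big)\le q^{b+i-1-m}.$$
So dependence modulo $Y$ has probability at most $2/(q-1)$. After conditioning, it has probability at most $2/(q-3)\le3/q$.

By (8), $|P(u,v)\cap\mathcal N_{L-1}(w)|\le3p/q$. Adding the bound on $|B_{L-2}(w)|$ from (9) proves property 5. ∎

## 4. The flag graphs are equilibria

Throughout this section, $G=G_{k,q}$ and $\alpha=3p/4$. By property 2, $1\le\alpha\le n$.

By property 4, every vertex has $D(u)\ge(L-1)n-\gamma p\ge(L-2)n$. In both the bilateral and the unilateral game, a star costs at most $4n^2$. So in both games
$$\frac{\operatorname{cost}(G)}{\mathrm{OPT}}\ge\frac{L-2}4=\frac{k-1}2,\qquad\text{while}\qquad\log n\le2k^2\log(q+1).\tag{10}$$

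### Proof of Theorem 2

Let $q\ge1000t$, so that $(2t+1)\gamma<1/4$. Suppose a coalition $\Gamma$ with $|\Gamma|\le t$ changes $G$ to $G'\ne G$. Choose $u\in\Gamma$ who gains $a$ edges and loses $b$ edges, with $a+b\ge1$. We show that her cost rises.

*Savings.* Suppose the distance from $u$ to $x$ falls. Then a shortest path in $G'$ uses a new edge. Its last new edge ends at some $w\in\Gamma$, so the path has length at least $1+\operatorname{dist}_G(w,x)$. The old distance was at most $L$, so the saving is at most $L-1-\operatorname{dist}_G(w,x)$. By property 4, the total saving is at most $t\gamma p$.

*Losses.* For each deleted edge $uv$, let
$$P'(v)=P(u,v)\setminus\Big(B_{L-2}(v)\cup\bigcup_{w\in\Gamma\setminus\{v\}}B_{L-1}(w)\Big),$$
where the balls are taken in $G$. These sets are disjoint. By properties 4 and 5, each has size at least $(1-(t+1)\gamma)p$.

Let $x\in P'(v)$. Since $u\in\Gamma\setminus\{v\}$, we have $\operatorname{dist}_G(u,x)=L$. Suppose $G'$ has a $u$–$x$ path of length at most $L$.

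* If the path has no new edge, then by property 3 it starts with the deleted edge $uv$, which is impossible.
* Otherwise its last new edge ends at some $w\in\Gamma$ with $x\in B_{L-1}(w)$. This forces $w=v$. Since $x\notin B_{L-2}(v)$, that new edge is the first edge of the path. It is then $uv$, which is again impossible.

So the distance from $u$ to each vertex of $P'(v)$ rises by at least one.

Altogether, the cost of $u$ rises by at least
$$\tfrac34p(a-b)+b\big(1-(t+1)\gamma\big)p-t\gamma p\ \ge\ (a+b)\big(\tfrac14-(t+1)\gamma\big)p-t\gamma p\ >\ 0.$$
Hence $G$ is a $t$-BSE, and (10) bounds its cost ratio.

For the first consequence, fix a prime $q\in[1000t,2000t]$ and let $k\to\infty$ in (10). For the second, fix $k$ and let $q\to\infty$. Then $n\to\infty$ and $q+1\ge n^{1/(2k^2)}$, so eventually $q\ge1000\,t(n)$. This gives cost ratio at least $(k-1)/2$, and $k$ was arbitrary. ∎

### Proof of Theorem 3

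In the unilateral game, agent $u$ pays $D(u)$ plus $\alpha$ for each edge she owns. She may replace her own edges by any set of incident edges, without anyone's consent.

Let $k$ be large and let $q\in[k^6,2k^6]$ be prime. By property 2,
$$d^{L-1}=(q+1)^N/d^2\le(1+1/q)^Np.$$
So for large $k$, every $w$ satisfies $|B_{L-1}(w)|\le d^{L-1}+\gamma p\le1.1p$.

Give each edge to a uniformly random endpoint, independently. For distinct non-adjacent $u,w$, put
$$Z_{u,w}=\sum_{v:\ u\text{ owns }uv}|P(u,v)\cap B_{L-1}(w)|.$$
Each possible summand is present independently with probability $1/2$. Each is at most $\gamma p$ by property 5, and together they total at most $1.1p$ by disjointness. So $\mathbb EZ_{u,w}\le0.55p$, and Hoeffding's inequality gives
$$\Pr(Z_{u,w}>0.65p)\le\exp\Big(-\frac{2(0.1p)^2}{1.1\gamma p^2}\Big)=e^{-q/4400}.$$
There are only $n^2=e^{O(k^2\log k)}$ pairs. We can therefore fix an ownership with $Z_{u,w}\le0.65p$ for all of them.

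Buying a second copy of an existing edge only wastes $\alpha$. So suppose $u$ drops $b$ of her edges and buys edges to a set $A$ of $a$ non-neighbours, with $a+b\ge1$. As before, property 4 bounds her distance savings by $a\gamma p$.

Let $uv$ be a dropped edge. Let $x\in P(u,v)$ lie outside $B_{L-1}(u)$ and outside $B_{L-1}(w)$ for all $w\in A$. By property 3, the distance from $u$ to $x$ rises from $L$ to at least $L+1$. Over all dropped edges, the number of such $x$ is at least
$$b(1-\gamma)p-\sum_{w\in A}Z_{u,w}\ge b(1-\gamma)p-0.65ap.$$

The cost of $u$ therefore rises by at least
$$\tfrac34p(a-b)-a\gamma p+b(1-\gamma)p-0.65ap=a(0.1-\gamma)p+b(0.25-\gamma)p>0.$$
So the profile is a strict Nash equilibrium. By (10), its cost ratio is at least $(k-1)/2$, and $\log n=O(k^2\log k)$. Hence the ratio is $\Omega(\sqrt{\log n/\log\log n})$. ∎

## 5. The remaining range

Let $M_j(d)=1+d\sum_{i=0}^{j-1}(d-1)^i$ be the Moore bound.

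**Proposition 9.** Fix $L\ge3$ and let $d$ be sufficiently large. Any graph with maximum degree at most $d$, diameter at most $L$, and $n>M_L(d)-d$ vertices is a BSE for $\alpha=(d-1)^{L-1}/2$. It has $\rho\ge(L-1)/4$.

*Proof.* If a BFS level $1\le j<L$ had fewer than $d(d-1)^{j-1}$ vertices, then level $L$ would be short by at least $d-1$. This would give $n\le M_L(d)-d$. So the graph is $d$-regular, and every vertex has
$$D(u)=\sum_{j\ge0}(n-|B_j(u)|)=Ln-\Phi(d),$$
where $\Phi=\sum_{j=0}^{L-1}M_j$ is a polynomial of degree $L-1$. Since $\Phi(d)\le n$ and $\alpha\le n$, the bound on $\rho$ follows.

Suppose an improving move yields a graph of maximum degree $\Delta$.

If $\Delta>d$, then a vertex of degree $\Delta$ belongs to the coalition. Her gain implies $\alpha(\Delta-d)<Ln$, so $\Delta=O_L(d)$. It also implies
$$\alpha(\Delta-d)<\Phi(\Delta)-\Phi(d)=O_L(d^{L-2})(\Delta-d),$$
which is false for large $d$.

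So $\Delta\le d$. Consider a member whose new degree is $d-a$. None of her balls of radius less than $L$ has grown in size, and her ball of radius $L$ has at most $M_L(d)-2a\alpha$ vertices. Her distance cost thus rises by at least $(2a\alpha-d)^+\ge a\alpha$, so she does not gain. ∎

A constant PoA for BSE at all prices would therefore force every graph of large fixed diameter and sufficiently large maximum degree $d$ to miss the Moore bound by at least $d$. Whether this deficit is even unbounded is a question of Bermond and Bollobás. It is listed as open in [CK], although the earlier preprint [FJ] announces a positive answer.
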